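# An exact reduction theorem for the strengthened Broué abelian defect group conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the refinement of Broué's abelian defect group conjecture proposed by Kessar and Linckelmann implies its own equivariant form, in which the splendid Rickard complex is invariant under automorphisms and Frobenius twists. We deduce that the conjecture holds for all finite groups if and only if it holds for the groups with exactly one non-abelian composition factor. Both results are also true for Rickard's splendid form of the conjecture. As an application, the refined conjecture holds for every finite linear group of degree less than $p$ in characteristic $p$.

## 1. Introduction

Let $p$ be a prime. The usual approach to a global-local conjecture replaces it by a stronger *inductive condition*, which takes automorphisms into account, and then checks that condition for simple groups. A priori, the inductive condition could fail even if the conjecture is true. We show that this cannot happen for Broué's conjecture in the forms due to Rickard and to Kessar and Linckelmann.

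We write $k=\overline{\mathbb F}_p$, and $\sigma$ for the automorphism $x\mapsto x^p$ of $k$. The letter $\mathcal O$ denotes a field of characteristic $p$, or a complete discrete valuation ring with such a residue field. Groups denoted by roman letters are finite, and modules are finitely generated.

A *splendid Rickard complex* between sums of blocks $\mathcal OGb$ and $\mathcal OHd$ is a bounded complex $X$ of $p$-permutation bimodules, projective on either side, such that $X\otimes_{\mathcal OH}X^*$ and $X^*\otimes_{\mathcal OG}X$ are homotopy equivalent to $\mathcal OGb$ and $\mathcal OHd$.

**Conjecture 1.1** ([KL]). *A block $\mathcal OGb$ with abelian defect group $P$ is splendidly Rickard equivalent to its Brauer correspondent $\mathcal ON_G(P)c$.*

The case $\mathcal O=k$ is Rickard's form of Broué's conjecture. The complexes constructed below have all their vertices in $\Delta P=\{(u,u)\mid u\in P\}$, up to conjugation, so this may be added to the definition.

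The group $\mathrm{Sym}(G)=\mathrm{Aut}(G)\times\mathbb Z$ acts on the ring $kG$ by
$$(\alpha,m):\ \sum a_gg\longmapsto\sum\sigma^m(a_g)\,\alpha(g).$$
We call $m$ the *degree* of $(\alpha,m)$, and write $\sigma^m$ for $(1,m)$. Let $\Gamma\le\mathrm{Sym}(G)$ contain $\mathrm{Inn}(G)$ and fix a block $b$ of $kG$ with abelian defect group $P$. Let $\Gamma_P$ be the stabiliser of $P$ in $\Gamma$.

- The block $b$ is **$\Gamma$-good** if some splendid Rickard complex between $kGb$ and $kN_G(P)c$ is homotopy equivalent to all its twists by $\Gamma_P$.
- The group $\Gamma$ is **coprime** if $(\Gamma\cap\mathrm{Aut}(G))/\mathrm{Inn}(G)$ is a $p'$-group. Elements of non-zero degree may still involve automorphisms of order divisible by $p$.
- Let $S$ be a non-abelian simple group. The block $b$ has **type $S$** if $O_p(G)=1$ and $G=KP$, where $K\trianglelefteq G$ is quasi-simple, $K/Z(K)\cong S$ and $K\cap P\neq1$.

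Our main result is the following. The class $\mathcal S$ may consist of all non-abelian simple groups.

**Theorem 1.2.** *Let $\mathcal S$ be a class of non-abelian simple groups which is closed under taking non-abelian simple sections. The following are equivalent.*

1. *Conjecture 1.1 holds for all groups whose non-abelian composition factors lie in $\mathcal S$.*
2. *Conjecture 1.1 holds for all groups with exactly one non-abelian composition factor, counted with multiplicity, provided that this factor lies in $\mathcal S$.*
3. *Every block of type $S\in\mathcal S$ is $\Gamma$-good for every coprime $\Gamma$ fixing it.*
4. *Every block with abelian defect groups of a group as in* (1) *is $\Gamma$-good for every coprime $\Gamma$ fixing it.*

*The statements remain equivalent if Conjecture 1.1 is restricted to $\mathcal O=k$ and $\Gamma$ is restricted to degree zero.*

The passage from the bare conjecture to its equivariant form rests on the next statement, which does not use the classification of finite simple groups.

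**Theorem 1.3.** *Let $b$ be a block of $kG$ with abelian defect groups, fixed by a coprime group $\Gamma$. There is a group $\widetilde G=(G\times V\times C)\rtimes A$, with $V$ and $C$ abelian, such that Conjecture 1.1 for $\widetilde G$ implies that $b$ is $\Gamma$-good. If $\mathrm{Out}(G)$ is solvable, so is $A$. If $\Gamma$ has degree zero, only the case $\mathcal O=k$ of the conjecture is needed.*

So a block with no invariant complex would give an explicit counterexample to the conjecture itself. Here are two further consequences.

**Corollary 1.4.** *Assume Conjecture 1.1 for all groups.*

*(a) Let $K\trianglelefteq G$ have $p'$-index. Let $d$ be a $G$-stable block of $kK$ with abelian defect group $P$ and coefficients in $\mathbb F_q$. Then there is a $G/K$-graded splendid Rickard complex between $\mathbb F_qGd$ and $\mathbb F_qN_G(P)\mathrm{Br}_P(d)$.*

*(b) Let $b$ be a block of $G$ with abelian defect group $P$. Let $\alpha$ be any automorphism of $G$ normalising $P$, and let $\tau\in\mathrm{Gal}(\mathbb Q(e^{2\pi i/|G|})/\mathbb Q)$ raise $p'$-roots of unity to a fixed power of $p$. If $(\alpha,\tau)$ fixes $b$, then it fixes equally many irreducible characters in $b$ and in $c$.*

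We also obtain an unconditional result. By a simple group of Lie type we mean the central quotient of the fixed points of a Steinberg endomorphism on a simply connected simple algebraic group.

**Theorem 1.5.** *Suppose that every non-abelian simple section of $G$ is of Lie type in characteristic $p$ or has cyclic, possibly trivial, Sylow $p$-subgroups. Then Conjecture 1.1 holds for $G$. In particular, it holds if $G$ has a faithful representation of degree less than $p$ in characteristic $p$.*

For principal blocks over splitting fields, Marcus [Ma] reduced Broué's conjecture to an equivariant statement for simple groups; see also [CR, §4] and [Ro3]. Zhou [Zh] showed that a stability condition suffices there. Theorem 1.3 and Lemma 4.1 show that such hypotheses are necessary. The Alperin–McKay–Navarro conjecture, whose abelian defect case follows from Conjecture 1.1, has been reduced to an inductive condition by Chen [Ch].

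Conjecture 1.1 is known for cyclic blocks [KL], for ${\rm SL}(2,p^n)$ and ${\rm GL}(2,p^n)$ [HLZ], and for groups with $G=O_{p',p,p'}(G)$ [Mi]; further cases are listed in [DH]. Theorem 1.5 contains the last two results and extends [HL] to arbitrary coefficients.

We do not prove Conjecture 1.1 in general. Nor do we decide whether the case $\mathcal O=k$ implies the other cases.

Theorem 1.3 is proved in Section 3. Sections 4 and 5 supply the Clifford theory needed for Theorem 1.2, which is proved in Section 6. Theorem 1.5 is proved in Section 7.

## 2. Splendid Rickard complexes and coefficient rings

A $(kG,kH)$-bimodule is viewed as a $k[G\times H]$-module through $(g,h)m=gmh^{-1}$. We take Rickard complexes to be *minimal*, that is, without contractible summands. Homotopy equivalent minimal complexes are isomorphic, and a minimal Rickard complex between blocks is indecomposable.

A complex is *stable* under a group if it is isomorphic to all its twists. Inner automorphisms fix every isomorphism class. For a group $\Lambda$ mapping to $\mathrm{Sym}(G)$, the terms "$\Lambda$-good" and "coprime" refer to the group generated by $\mathrm{Inn}(G)$ and the image of $\Lambda$.

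We write $U(R)$ for the Brauer construction. A *Brauer pair* of a $p$-permutation module $U$ is a pair $(R,\varepsilon)$ with $\varepsilon U(R)\ne0$. The following result goes back to Rickard [Ri2] and Puig [Pu]. In this form it is due to Breland and Miller [BM], building on [BP].

**Proposition 2.1.** *Let $X$ be a splendid Rickard complex between blocks $kGb$ and $kHd$. There are maximal Brauer pairs $(P,e)$ of $b$ and $(P',f)$ of $d$, and an isomorphism $\varphi:P'\to P$ of their fusion systems, with the following properties. Write $\Delta_\varphi Q=\{(\varphi(u),u)\mid u\in Q\}$, and denote the blocks in the subpairs by $e_Q$ and $f_Q$.*

*(a) Every Brauer pair of a term of $X$ is conjugate to a subpair of $(\Delta_\varphi P',e\otimes f)$.*

*(b) For $Q\le P'$, the complex $e_{\varphi(Q)}X(\Delta_\varphi Q)f_Q$ is a splendid Rickard complex between $kC_G(\varphi(Q))e_{\varphi(Q)}$ and $kC_H(Q)f_Q$.*

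**Lemma 2.2.** *Suppose that $P$ is abelian. Exactly one indecomposable summand $M(X)$ of $\bigoplus_nX_n$, counted with multiplicity, has vertices of order $|P|$. Its Green correspondent $\mathcal L(X)$ for $N_G(P)\times N_H(P')$ induces a Morita equivalence between the Brauer correspondents of $b$ and $d$.*

*Proof.* Put $\Delta=\Delta_\varphi P'$, and let $Y$ be the stabiliser of $(\Delta,e\otimes f)$. By Proposition 2.1(a), $Z=eX(\Delta)f$ is a complex of projective $k[Y/\Delta]$-modules. The indecomposable summands of its terms correspond to the summands in question. A non-isomorphism between indecomposable $p$-permutation modules with vertex $\Delta$ induces a non-isomorphism of their Brauer quotients, so $Z$ is minimal.

The algebras $kC_G(P)e$ and $kC_H(P')f$ are matrix algebras over the local algebra $kP$. By Proposition 2.1(b), the homology of $Z$ is therefore an invertible bimodule in a single degree. A minimal bounded complex of projective-injective modules with homology in one degree is concentrated in that degree. This proves the first assertion. The second is [BP, Theorem 1.3(d)]. $\square$

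Put $N=N_G(P)$. A splendid Rickard complex $X$ between $kGb$ and $kNc$ is **normalised** if $M(X)$ lies in degree $0$ and $\mathcal L(X)\cong kNc$. We may then take $\varphi=\mathrm{id}$ and $f=e$ in Proposition 2.1. Moreover
$$X(\Delta P)\cong kC_G(P)c\tag{2.1}$$
as modules for $N_{G\times N}(\Delta P)$.

**Lemma 2.3.** *Let $\Lambda$ map to $\mathrm{Sym}(G)$ and to $\mathrm{Sym}(H)$ with equal degrees, fixing blocks $b$ and $d$ with abelian defect groups. Suppose that there is a $\Lambda$-stable splendid Rickard complex between $kGb$ and $kHd$. If $d$ is $\Lambda$-good, for example if it has a normal defect group, then $b$ is $\Lambda$-good by means of a normalised complex.*

*Proof.* Replace $\Lambda$ by $(G\times H)\rtimes\Lambda$, and then by the stabiliser of defect groups $P$ and $P'$. Composition gives a stable splendid Rickard complex $X$ between $kGb$ and the Brauer correspondent of $d$. The bimodule $\mathcal L(X)$ is stable too, and hence so is $X'=X\otimes\mathcal L(X)^*$.

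Tensoring with an invertible trivial source bimodule preserves indecomposability and the orders of vertices. So $M(X')=M(X)\otimes\mathcal L(X)^*$. The restriction of this module to $N\times N$ has the summand $\mathcal L(X)\otimes\mathcal L(X)^*\cong kNc$, which must be its Green correspondent. Thus a shift of $X'$ is normalised. $\square$

In particular, every $\Gamma$-good block has a normalised $\Gamma_P$-stable complex.

**Lemma 2.4.** *Conjecture 1.1 holds for $G$ if and only if each block of $kG$ with abelian defect groups is $\langle\sigma^m\rangle$-good whenever $\sigma^m$ fixes it and $m\ge1$.*

*Proof.* For necessity, extend scalars from $\mathbb F_{p^m}$.

Conversely, a normalised $\sigma^m$-stable complex $X$ has a $\sigma^m$-semilinear automorphism commuting with $G\times N$. By Lang's theorem, the fixed points form an $\mathbb F_{p^m}$-structure on $X$. This is a splendid Rickard complex with the same vertices [KL, Proposition 4.5, Lemmas 5.1 and 5.2]. So $b$ and $c$ are splendidly Rickard equivalent over $\mathbb F_p[b]$. The lifting theorem [Ri2, Theorem 5.2] and the proof of [KL, Theorem 1.12] now give the conjecture for every $\mathcal O$; see also [HLZ, §1]. $\square$

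## 3. Proof of Theorem 1.3

There are two devices. A normal $p$-subgroup $V$ turns automorphisms of $G$ into fusion, which splendid complexes respect. A cyclic $p'$-group $C$ ties an automorphism to a Frobenius twist without enlarging the defect group. The second device is related to the non-saturated fusion systems of [BKY].

**Step 1: a supplement to the inner automorphisms.** Among the subgroups $\Gamma'$ with $\Gamma=\mathrm{Inn}(G)\Gamma'$, choose one for which $U=\Gamma'\cap\mathrm{Aut}(G)$ has least order. Put $I=U\cap\mathrm{Inn}(G)$.

For a Sylow subgroup $T$ of $I$ we have $\Gamma'=IN_{\Gamma'}(T)$, so $T\trianglelefteq U$ by minimality. Thus $I$ is nilpotent. Since $U/I$ is a $p'$-group, $U=O_p(I)\rtimes U_1$ for a $p'$-group $U_1$, and all such complements are conjugate.

We can therefore generate the cyclic group $\Gamma'/U\le\mathbb Z$ by an element $\gamma=(\alpha,m)$ normalising $U_1$, with $m\ge0$. We take $\gamma=1$ if $m=0$. Then $U_1\langle\gamma\rangle$ is again a supplement, so $U=U_1$. We have shown that
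$$\Gamma=\mathrm{Inn}(G)\,U\langle\gamma\rangle,$$
where $U$ is a $p'$-group normalised by $\gamma$. It is solvable if $\mathrm{Out}(G)$ is.

**Step 2: the group $\widetilde G$.** If $m=0$, put $n=1$ and $C=1$. Otherwise let $n$ be the order of $\alpha$, and let $C$ be cyclic of order $p^{mn}-1$.

Let $A=U\rtimes\langle a\rangle$, where $a$ has order $n$ and acts on $U$ as $\alpha$ does. The group $A$ acts

- on $G$, with $a$ acting as $\alpha$;
- on $C$, with $U$ acting trivially and $a$ acting by $x\mapsto x^{p^m}$;
- on the additive group $V=\mathbb F_pA$, by left multiplication.

Put
$$G_0=G\times V\times C,\qquad G_1=G_0\rtimes U,\qquad\widetilde G=G_0\rtimes A.$$

Let $\theta:C\to k^\times$ be faithful, and let $e_\theta=|C|^{-1}\sum_x\theta(x)^{-1}x$. No non-trivial power of $a$ fixes $e_\theta$. Let $\gamma_1\in\mathrm{Sym}(\widetilde G)$ be conjugation by $a$ in degree $m$. Then
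$$\gamma_1(e_\theta)=|C|^{-1}\sum_x\theta(x)^{-p^m}x^{p^m}=e_\theta .$$
Hence the block $b_1=be_\theta$ of $kG_0$ is fixed by $\gamma_1$, and its stabiliser in $\widetilde G$ is $G_1$.

Since $U$ acts faithfully on $V$, we have $C_{G_1}(V)=G_0$. All block idempotents of $kG_1$ therefore lie in $kG_0$, so $b_1$ is a block of $kG_1$. As $U$ is a $p'$-group, $D=P\times V$ is a defect group of $b_1$.

The sum $\tilde b$ of the $\langle a\rangle$-conjugates of $b_1$ is a block of $k\widetilde G$ with the same abelian defect group. It is fixed by $\sigma^m$, because $\sigma^m(b_1)=a^{-1}b_1a$.

**Step 3: recovering $G$.** The conjecture for $\tilde b$, over $\mathbb F_{p^m}$ if $m>0$ and over $k$ if $m=0$, says that $\tilde b$ is $\langle\sigma^m\rangle$-good. Equivalently, it is $\langle\gamma_1\rangle$-good.

The Fong–Reynolds bimodule $b_1k\widetilde G$ is a $\gamma_1$-stable splendid Morita equivalence. By Lemma 2.3, there is a normalised complex $X$ for $kG_1b_1$ which is stable under the stabiliser $\Gamma_1$ of $D$ in $\mathrm{Inn}(G_1)\langle\gamma_1\rangle$. The image of $\Gamma_1$ in $\mathrm{Sym}(G)$ is exactly $\Gamma_P$.

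The centraliser of $V$ in $N_{G_1}(D)$ is $N\times V\times C$. The Brauer correspondent $ce_\theta$ of $b_1$ is a single block of this centraliser. By Proposition 2.1(b), $X(\Delta V)$ is a splendid Rickard complex between
$$kG_0b_1\cong kGb\otimes kV\quad\text{and}\quad k[N\times V\times C]ce_\theta\cong kNc\otimes kV .$$
It is $\Gamma_1$-stable, since $\Gamma_1$ normalises $V$.

The left and right actions of $V$ on $X(\Delta V)$ agree and are free. So the homotopy equivalences that make it a Rickard complex are $kV$-linear, and they survive the base change $kV\to k$. Hence $X(\Delta V)\otimes_{kV}k$ is a splendid Rickard complex between $kGb$ and $kNc$. It is stable under $\Gamma_P$. $\square$

If $m=0$ and $b$ is principal, then $\tilde b$ is principal too.

## 4. Rickard equivalences and normal subgroups

The first lemma extends a complex to a diagonal subgroup, as in [Ma] and [Zh]. Normalisation makes the extension canonical.

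**Lemma 4.1.** *Let $K$ be a $\Gamma$-invariant subgroup of $p'$-index in $G$. Let $d$ be a $\Gamma$-stable block of $kK$ with abelian defect group $P$. If $d$ is $\Gamma$-good, so is every $\Gamma$-stable block $b$ of $kG$ covering $d$.*

*Proof.* Put $d'=\mathrm{Br}_P(d)$, $D_0=K\times N_K(P)$ and $D=D_0\Delta N$. By the Frattini argument, $F=D/D_0$ is isomorphic to $G/K$. Let $X$ be a normalised $\Gamma_P$-stable complex for $d$. In particular, $X$ is $D$-stable.

Consider the pairs $(x,f)$, where $x\in D$ and $f$ is a $k$-linear chain automorphism of $X$ with $fy=(xyx^{-1})f$ for all $y\in D_0$. Factor out the pairs $(y,y)$ with $y\in D_0$, and the pairs $(1,f)$ with $f\in1+J(\mathrm{End}(X))$. Since $\mathrm{End}(X)$ is local, the result is a central extension $\mathcal E(X)$ of $F$ by $k^\times$.

The group $1+J(\mathrm{End}(X))$ is filtered by $k$-vector spaces, and $F$ is a $p'$-group. So the isomorphism classes of extensions of $X$ to $D$ correspond bijectively to the splittings of $\mathcal E(X)$.

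The same applies to the indecomposable module $X(\Delta P)$ and the groups $N_{D_0}(\Delta P)\trianglelefteq N_D(\Delta P)$, whose quotient is again $F$. The Brauer construction gives a homomorphism $\mathcal E(X)\to\mathcal E(X(\Delta P))$. It is the identity on $k^\times$ and on $F$, so it is an isomorphism.

By (2.1), $X(\Delta P)\cong kC_K(P)d'$, and this module extends with $\Delta N$ acting by conjugation. Hence there is a unique extension $\widehat X$ of $X$ with $\widehat X(\Delta P)\cong kC_K(P)d'$ as $N_D(\Delta P)$-modules. By uniqueness, $\widehat X$ is $\Gamma_P$-stable. Its terms are $p$-permutation modules, since $F$ is a $p'$-group.

The natural maps $kKd\to X\otimes X^*$ and $kN_K(P)d'\to X^*\otimes X$ are equivariant for $\Delta G$ and $\Delta N$ respectively. By averaging over $F$, their cones remain contractible for the enlarged groups. On inducing, we find that $\widetilde X=\mathrm{Ind}_D^{G\times N}\widehat X$ is a $G/K$-graded splendid Rickard complex between $kGd$ and $kNd'$, as in [Ma].

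Its summand $b\widetilde X$ is a $\Gamma_P$-stable Rickard complex between $kGb$ and a block of $kN$ with normal defect group $P$. Apply Lemma 2.3. $\square$

The next lemma is essentially due to Koshitani and Külshammer [KK].

**Lemma 4.2.** *Let $H/K$ be an abelian $p$-group, and let $d$ be an $H$-stable block of $kK$. Suppose that $d$ has an abelian defect group $P$ as a block of $kH$. Then every coset of $K$ supports a unit of $Z(kHd)$.*

*Proof.* Let $(P,e)$ be a maximal Brauer pair, with inertial quotient $E$. We have $H=KP$, $P=[P,E]\times C_P(E)$ and $[P,E]\le K$. So each coset of $K$ contains some $u\in C_P(E)$.

The orbit sum $y$ of $ue$ under $N_H(P)$ is a central unit of $kC_H(P)\mathrm{Br}_P(d)$, supported on $uK$. Write $d=\mathrm{Tr}_P^H(x)$ with $x\in(kKd)^P$. Then $z=\mathrm{Tr}_P^H(xy)$ is central and supported on $uK$, and $\mathrm{Br}_P(z)=y$. So $z$ is not nilpotent, and hence it is a unit of the local algebra $Z(kHd)$. $\square$

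We now lift complexes through a central $p$-subgroup $Z$ of $G$; compare the appendix of [Ro2]. Bars denote reduction modulo $Z$.

Fix a maximal Brauer pair $(P,e)$ of $b$, with $P$ abelian and inertial quotient $E$. Choose source idempotents $j\in(kNc)^P$ and $i\in(kGb)^P$ associated with $e$, such that $ij=ji=i$.

Call a $(P\times P)$-set *admissible* if each point stabiliser has the form $\{(\psi(u),u)\mid u\in Q\}$, with $Z\le Q\le P$ and $\psi\in E$. Admissible bisets are closed under composition and opposites. The source algebras $ikGi$ and $jkNj$ have admissible bases [Li2, §8.7].

For $G_1,G_2\in\{G,N\}$, with corresponding idempotents $i_1,i_2\in\{i,j\}$, let $\mathcal C(G_1,G_2)$ consist of the summands of the bimodules
$$kG_1i_1\otimes_{kP}k\Omega\otimes_{kP}i_2kG_2,\qquad\Omega\text{ admissible}.\tag{4.1}$$
These categories contain the two block algebras and are closed under duals and tensor products. They do not depend on the choices of $e$, $i$ and $j$.

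**Lemma 4.3.** *(a) For $U,U'\in\mathcal C(G_1,G_2)$, the $kZ$-module $\mathrm{Hom}(U,U')$ is free, and $\mathrm{Hom}(U,U')\otimes_{kZ}k\cong\mathrm{Hom}(\bar U,\bar U')$.*

*(b) A normalised complex $\bar X$ for $\bar b$ lifts to a complex $X$ with terms in $\mathcal C(G,N)$. The lift is unique up to homotopy equivalence, and it is a splendid Rickard complex.*

*(c) The lift is stable under every element of $\mathrm{Sym}(G)$ that fixes $b$, $P$, $Z$ and the isomorphism class of $\bar X$. In particular, if $Z$ is $\Gamma$-invariant and $\bar b$ is $\Gamma$-good, then $b$ is $\Gamma$-good.*

*Proof.* (a) We may assume that $U$ and $U'$ have the form (4.1). Then $i_1U'i_2=k\Omega'$ with $\Omega'$ admissible, and $\mathrm{Hom}(U,U')=\mathrm{Hom}_{P\times P}(k\Omega,k\Omega')$. This space has a basis indexed by the orbits of $P\times P$ on $\Omega\times\Omega'$.

The group $Z$ permutes these orbits freely. Indeed, suppose that $(\omega,z\omega')=(v,u)(\omega,\omega')$. Then $v=\psi(u)$ and $z^{-1}v=\psi'(u)$ for some $\psi,\psi'\in E$. So $z\in[P,E]\cap C_P(E)=1$. The $Z$-orbits on this basis index the corresponding basis of $\mathrm{Hom}(\bar U,\bar U')$, which proves (a).

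(b) The same count shows that $(ikGi)^P$ maps onto $(\bar ik\bar G\bar i)^{\bar P}$, and likewise for $j$. So $\bar i$ and $\bar j$ are source idempotents. They belong to the same Brauer pair $(\bar P,\bar e)$, because $\bar i\bar j=\bar i$. The stabilisers in the basis of $\bar ik\bar G\bar i$ show that the automiser of $\bar P$ in the fusion system of $\bar b$ is the image of $E$.

A term $\bar U$ of $\bar X$ is a summand of $k\bar G\bar i\otimes_{k\bar P}\bar i\bar U\bar j\otimes_{k\bar P}\bar jk\bar N$. Each point stabiliser in a permutation basis of $\bar i\bar U\bar j$ gives a Brauer pair of $\bar U$ contained in $(\bar P\times\bar P,\bar e\otimes\bar e)$. By Proposition 2.1(a), this basis is therefore of the form $\Omega/Z$ with $\Omega$ admissible.

Let $\Lambda$ be the endomorphism algebra of an additive generator of $\mathcal C(G,N)$. By (a), $\Lambda$ is free over $kZ$, and we may view $\bar X$ as a complex of projective modules over $\Lambda\otimes_{kZ}k$. Since $\bar X$ is a Rickard complex, $\mathrm{Hom}(\bar X,\bar X[n])=0$ in the homotopy category for $n\neq0$. Vanishing for $n=2$ gives the existence of a lift, and vanishing for $n=1$ gives its uniqueness [Ri1, §3].

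The cones of $kGb\to X\otimes X^*$ and $kNc\to X^*\otimes X$ have terms in $\mathcal C(G,G)$ and $\mathcal C(N,N)$, and their reductions are contractible. By (a), reduction is surjective on morphisms and has nilpotent kernel. So the cones are contractible.

(c) Such an element preserves $\mathcal C(G,N)$, so this follows from uniqueness. $\square$

**Lemma 4.4.** *In the situation of Lemma 4.2, let $\Gamma\le\mathrm{Sym}(H)$ contain $\mathrm{Inn}(H)$ and fix $K$ and $d$. If $d$ is $\Gamma$-good as a block of $kH$, then it is $\Gamma$-good as a block of $kK$.*

*Proof.* Put $R=H/K$ and $N=N_H(P)$. Let $X$ be a normalised $\Gamma_P$-stable complex for $kHd$. Its lift to $H\times R$, in the sense of Lemma 4.3, is $X\otimes kR$. By Lemma 4.3(c), this lift is stable under the automorphism $(h,r)\mapsto(h,r\cdot hK)$.

Put $D=\{(h,n)\in H\times N\mid hK=nK\}$. Restricting the resulting isomorphism to $H\times N$ gives
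$$\mathrm{Ind}_D^{H\times N}\mathrm{Res}_DX\cong X^{\oplus|R|}.$$
Let $X_0$ be an indecomposable summand of $\mathrm{Res}_DX$. Green's indecomposability theorem, whose proof applies to complexes, shows that $X\cong\mathrm{Ind}_D^{H\times N}X_0$. Thus $X$ is $R$-graded with identity component $X_0$.

The central units of Lemma 4.2 show that all homogeneous components are isomorphic as complexes of $kD$-modules. So $X_0$ is determined by $X$ up to isomorphism, and it is $\Gamma_P$-stable.

Take the identity components of the graded homotopy equivalences $kHd\to X\otimes X^*$ and $kNc\to X^*\otimes X$. They show that $X_0$ is a splendid Rickard complex between $kKd$ and $k[N\cap K]c$. The latter is a block with normal defect group $P\cap K$. Apply Lemma 2.3. $\square$

## 5. Morita equivalences with endopermutation source

The construction in the next lemma is due to Rickard [Ri2, §7] and Linckelmann [Li1]. We need it to be independent of choices.

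**Lemma 5.1.** *Let $M$ be a bimodule with endopermutation source which induces a Morita equivalence between $kGb$ and $kHd$. Suppose that $b$ has abelian defect groups. Then so does $d$, and there is a splendid Rickard complex $Y(M)$ with homology $M$ whose isomorphism class is compatible with all twists of $M$. In particular, $Y(M)$ is stable whenever $M$ is.*

*Proof.* We use Puig's theorem ([Pu, Chapter 7], [Li2, §9.11]). The defect groups and fusion systems of $b$ and $d$ can be identified in such a way that $M$ has vertex $\Delta P$ and a fusion-stable source $V$. Moreover, $M$ is a summand of
$$\Phi(V)=kGi\otimes_{kP}\mathrm{Ind}_{\Delta P}^{P\times P}(V)\otimes_{kP}jkH$$
for suitable source idempotents $i$ and $j$. The vertex, the source and the Brauer pair of $i\otimes j$ form a source triple of $M$, which is unique up to conjugation [Bi].

By Dade's classification [Da], the class of $V$ in the Dade group is uniquely of the form $\sum_Qn_Q\Omega_{P/Q}$, subject to the following conditions:

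- $n_Q=0$ if $|P/Q|\le2$;
- $n_Q\in\{0,1\}$ if $P/Q$ is cyclic of larger order;
- $n_Q\in\mathbb Z$ otherwise.

Put
$$W=\bigotimes_Q\big(k[P/Q]\to k\big)^{\otimes n_Q},$$
with $k[P/Q]$ in degree $0$ and negative powers read as duals. This complex is defined over $\mathbb F_p$ and depends only on $V$. The complex $W^*\otimes W$ is split, the homology of $W$ lies in degree $0$, and $V$ is a summand of $H_0(W)$.

The inertial quotient fixes $V$, so it fixes $W$ up to isomorphism. As $P$ is abelian, it follows that $W$ is fusion-stable.

Let $T=\Phi(W)$. Its homology is $\Phi(H_0(W))$, which is projective on either side and has $M$ as a summand. Decompose $ikGi$ into transitive permutation $(kP,kP)$-bimodules. By fusion-stability, $T^*\otimes_{kG}T$ becomes a sum of complexes obtained by additive functors from restrictions of $W^*\otimes W$. It is therefore split, and so is $T\otimes_{kH}T^*$.

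Taking $H$-fixed points shows that the endomorphism algebra of $T$ in the homotopy category is $\mathrm{End}(H_0(T))$. Hence $T$ has a summand $Y(M)$ with homology $M$, unique up to homotopy equivalence. The complexes $Y(M)^*\otimes Y(M)$ and $Y(M)\otimes Y(M)^*$ are split, with homology $kHd$ and $kGb$. So $Y(M)$ is a splendid Rickard complex. All choices were unique up to conjugation, and each step commutes with twisting. $\square$

A block is *inertial* if it is Morita equivalent to its Brauer correspondent through a bimodule with endopermutation source. The following lemma is used only in Section 7.

**Lemma 5.2.** *An inertial block with abelian defect groups is $\Gamma$-good for every $\Gamma$ fixing it.*

*Proof.* Let $M$ and $M'$ be two such bimodules. Then $M'\cong M\otimes L$, where $L$ is an invertible $(kNc,kNc)$-bimodule with an endopermutation source $V$.

The module $L\otimes_{kP}k$ is the image under $L$ of the semisimple module $kNc/J(kP)kNc$, so $P$ acts trivially on it. Its restriction to $P$ has $V$ as a summand. Hence $V=k$.

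It follows that $jL\cong j'kN$ for a source idempotent $j'$, after twisting the action of $P$ by an automorphism. The construction in Lemma 5.1 then gives $Y(M')\cong Y(M)\otimes L$, and so $\mathcal L(Y(M'))\cong\mathcal L(Y(M))\otimes L$.

Therefore $M\otimes\mathcal L(Y(M))^*$ does not depend on $M$. It is thus $\Gamma_P$-stable, and Lemma 5.1 applies to it. $\square$

## 6. Proof of Theorem 1.2

Suppose that $H=KP$ has a block of type $S$. Then $Z(K)$ is a $p'$-group, and $C_H(K)$ is the direct product of $Z(K)$ and a normal $p$-subgroup of $H$. Hence $C_H(K)=Z(K)$.

An automorphism of $H$ that is trivial on $K$ is given by a cocycle $H/K\to Z(K)$, so it is inner by coprimality. By Schreier's conjecture, $\mathrm{Out}(H)$ is therefore solvable.

Theorem 1.3 now gives (2) $\Rightarrow$ (3), because $S$ is the only non-abelian composition factor of the group it produces. The implication (1) $\Rightarrow$ (2) is trivial, and (4) $\Rightarrow$ (1) is Lemma 2.4. The remaining implication follows from the next proposition.

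**Proposition 6.1.** *Suppose that, for each non-abelian simple section $S$ of $G$, all blocks of type $S$ are good for all coprime groups fixing them. Then a block $b$ of $kG$ with abelian defect group $P$ is $\Gamma$-good for every coprime $\Gamma$ fixing it. If $\Gamma$ has degree zero, the hypothesis is needed only in degree zero.*

*Proof.* Choose a counterexample with $(|G:Z(G)|,|G|)$ lexicographically minimal. No step below introduces a new non-abelian simple section, or a non-zero degree when $\Gamma$ has degree zero. For covering blocks we use [Al, §15, Theorem 1].

**Step 1.** *For each $\Gamma$-invariant subgroup $L$, the block $b$ covers a unique block of $kL$.*

Otherwise let $d$ be a covered block, and let $T<G$ and $\Gamma_d$ be its stabilisers. The group $\Gamma_d$ is coprime on $T$. By minimality, the Fong–Reynolds correspondent $b_T$ of $b$ is $\Gamma_d$-good. Since $\Gamma=\mathrm{Inn}(G)\Gamma_d$, Lemma 2.3 applied to $kGb_T$ gives a contradiction.

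The covered block is thus $\Gamma$-stable, and $P\cap L$ is one of its defect groups.

**Step 2.** *No proper $\Gamma$-invariant subgroup has $p'$-index or contains $C_G(P)$. Moreover $O_p(G)=1$.*

The group $\Gamma$ is coprime on a $\Gamma$-invariant subgroup of $p'$-index. So the first assertion follows from Lemma 4.1.

Suppose that $L\ge C_G(P)$ is $\Gamma$-invariant. Then $b$ is the only block covering the block of $kL$ from Step 1. So $PL/L=1$ is a Sylow $p$-subgroup of $G/L$, and $L=G$.

Taking $L=C_G(O_p(G))$ shows that $O_p(G)$ is central. It is then trivial by Lemma 4.3(c).

**Step 3.** *A $\Gamma$-invariant subgroup $L$ whose covered block $d$ has defect zero is central.*

This is Fong's reduction, in a form compatible with $\Gamma$. Write $\Sigma=kLd=\mathrm{End}_k(V)$, and put
$$\widehat G=\{(g,s)\in G\times\Sigma^\times\mid s\text{ acts on }\Sigma\text{ as }g\text{ does, and }\det(s)^{|L|}=1\}.$$
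This is a central extension of $G$ by a finite cyclic $p'$-group $\mu\le k^\times$. It contains $L$ as a normal subgroup through $x\mapsto(x,xd)$. The group $\Gamma$ acts on $H=\widehat G/L$, and this action is coprime.

Let $\varepsilon\in k\mu$ be the idempotent of the character $\lambda\mapsto\lambda^{-1}$. The map $(g,s)\mapsto s^{-1}g$ identifies $kH\varepsilon$ with the centraliser of $\Sigma$ in $kGd$. This gives a $\Gamma$-equivariant isomorphism $kGd\cong\Sigma\otimes kH\varepsilon$. So $b$ is Morita equivalent to a block of $kH$ through a $\Gamma$-stable summand of
$$V\otimes kH\varepsilon\cong\mathrm{Ind}_{\widehat G}^{G\times H}V.$$
This summand has endopermutation source, because $\mathrm{End}_k(V)$ is a summand of the permutation module $kL$.

If $L$ is not central, then $|H:Z(H)|\le|G:LZ(G)|<|G:Z(G)|$. Lemmas 5.1 and 2.3 then give a contradiction.

**Step 4: the structure of $G$.** By Steps 2 and 3, the Fitting subgroup of $G$ is $Z(G)$ and is a $p'$-group. Let $K_1,\dots,K_r$ be the components of $G$, and put $K=F^*(G)=Z(G)K_1\cdots K_r$. We have $r>0$, since otherwise $G=Z(G)$ and $P=1$.

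Let $d$ and $d_i$ be the blocks of $kK$ and $kK_i$ covered by $b$. Then $P\cap K=Q_1\times\dots\times Q_r$, where $Q_i=P\cap K_i$ is a defect group of $d_i$. Apply Step 3 to the product of the components with $Q_i=1$. It shows that every $Q_i$ is non-trivial.

Hence $C_G(P)$ normalises each $K_i$. By Step 2, so does $G$. Since $C_G(K)\le K$, the group $G/K$ embeds in $\prod_i\mathrm{Out}(K_i)$, and so it is solvable.

Apply Step 1 along the upper $p$-series of $G/K$. A stable block is covered by a unique block in each extension by a $p$-group, so $P$ covers each $p$-factor of this series. Thus $PK/K$ is an abelian Sylow $p$-subgroup of $G/K$, and $G/K$ has $p$-length at most one. By Step 2,
$$G=LP,\qquad\text{where }L/K=O_{p'}(G/K).$$
In particular, $b$ is also a block of $kL$.

**Step 5.** *We have $G=KP$.*

Put $H=KP$ and $B=kKd$. As a block of $kH$, the idempotent $d$ has defect group $P$. By Lemma 4.2, $P$ acts on $B$ by inner automorphisms. The elements of $G$ that act on $B$ by inner automorphisms form a $\Gamma$-invariant subgroup of $p'$-index. So all elements of $G$ do.

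The homogeneous units in the centraliser of $B$ in $kLd$ therefore form a central extension of $L/K$ by
$$Z(B)^\times=k^\times\times(1+J(Z(B))).$$
The second factor is a $p$-group of bounded exponent, and $L/K$ is a $p'$-group. So that factor splits off, and its unique complement is the set of $p'$-elements.

The span $T$ of this complement is a $\Gamma$-invariant twisted group algebra of $L/K$, and $kLd=B\otimes T$. As $T$ is semisimple, we have $b\in T$, and $\Sigma=Tb=\mathrm{End}_k(V)$ is a matrix algebra.

The $p$-group $H/K$ acts monomially on $T$, so $\Sigma$ is a permutation module for it. Its action on $\Sigma$ lifts uniquely to a homomorphism $\rho:H/K\to\Sigma^\times$. The elements $\rho(h)^{-1}hb$, for $h\in H$, centralise $\Sigma$. Comparing dimensions, we obtain a $\Gamma_P$-equivariant isomorphism
$$kGb\cong\Sigma\otimes kHd .$$

The bimodule $V\otimes kHd$ is therefore a $\Gamma_P$-stable Morita equivalence. Its restriction to $H\times H$ is a summand of $\mathrm{Ind}_{\Delta H}^{H\times H}V$. Since $|G:H|$ is prime to $p$, it has endopermutation source.

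For the same reason, $\Gamma_P$ is coprime on $H$. If $H<G$, then Lemmas 5.1 and 2.3 give a contradiction. So $G=KP$, and by Step 2 we even have $G=K_1\cdots K_rP$.

**Step 6: separating the components.** Put $P_i=P/C_P(K_i)$ and $H_i=K_iP/C_P(K_i)$. Then $d_i$ is a block of $kH_i$ with defect group $P_i$. The subgroup $O_p(H_i)$ lies in $P_i$ and centralises $K_i$, so it is trivial. Thus this block has type $K_i/Z(K_i)$.

Each element of $N_G(P)$ acts on $K_i$ as an element of $H_i$ does. By the remarks at the start of this section, it acts on $H_i$ as an inner automorphism. So the stabiliser of $i$ in $\Gamma_P$ is coprime on $H_i$, and the hypothesis applies to $d_i$.

Choose a stable complex for one index in each $\Gamma_P$-orbit, transport it to the other indices, and take the tensor product. This shows that $d^+=\bigotimes_id_i$ is a $\Gamma_P$-good block of $G^+=\prod_iH_i$.

Let $G^-\le G^+$ be generated by $\prod_iK_i$ and the diagonal image of $P$. The quotient $G^+/G^-$ is an abelian $p$-group. By Lemma 4.4, $d^+$ is $\Gamma_P$-good as a block of $kG^-$.

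The diagonal map $P\to\prod_iP_i$ is injective. Its image meets $\prod_iK_i$ in $\prod_iQ_i$, and it is the identity on that subgroup. Hence multiplication defines a $\Gamma_P$-equivariant surjection $G^-\to G$. The kernel is a central $p'$-subgroup, and the surjection induces an isomorphism $kG^-d^+\cong kGb$. By Lemma 2.3, $b$ is $\Gamma$-good. This is the final contradiction. $\square$

This completes the proof of Theorem 1.2.

*Proof of Corollary 1.4.* (a) Write $q=p^m$. The group generated by $\sigma^m$ and conjugation by $G$ is coprime on $K$. So $d$ is good for it by Theorem 1.3. The complex $\widehat X$ in the proof of Lemma 4.1 is then $\sigma^m$-stable. It descends to $\mathbb F_q$ as in Lemma 2.4, and we induce the descended complex to $G\times N$.

(b) Choose $m>0$ such that $\tau$ raises $p'$-roots of unity to the power $p^m$. The group $\mathrm{Inn}(G)\langle(\alpha,m)\rangle$ is coprime, so there is an $(\alpha,m)$-stable complex. Lift it to the Witt vectors. Its virtual character takes values in the field generated by the $|G|_{p'}$-th roots of unity, so it is fixed by $(\alpha,\tau)$. The resulting perfect isometry is therefore equivariant. $\square$

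## 7. Proof of Theorem 1.5

**Lemma 7.1.** *Let $A$ and $B$ be symmetric $k$-algebras. Let $\Pi$ be a projective $(A,B)$-bimodule, and let $M$ be a bimodule which is projective on either side. Any two complexes of bimodules $\Pi\to M$ which are tilting complexes for $A$ are isomorphic.*

*Proof.* For such a complex, the map $\mathrm{End}_A(\Pi)\oplus\mathrm{End}_A(M)\to\mathrm{Hom}_A(\Pi,M)$ induced by the differential is surjective. Its target is a projective $(B,B)$-bimodule. So it splits, and it remains surjective on $B$-central elements.

The differential therefore has an open orbit under $\mathrm{Aut}(\Pi)\times\mathrm{Aut}(M)$ in the vector space of bimodule maps. There is at most one open orbit. $\square$

Below, $P(T)$ denotes a projective cover of $T$.

**Proposition 7.2.** *Every block of $k\,{\rm SL}(2,p^n)$ is $\Gamma$-good for every $\Gamma$ fixing it.*

*Proof.* We may assume that the block $A$ has full defect. Let $B$ be its Brauer correspondent. We use the construction of Okuyama [Ok] and Yoshii [Yo], as stated in [HLZ, Theorem 3.1, Remark 4.1, Propositions 5.2 and 5.6].

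It provides symmetric algebras $A_0=A,\dots,A_{s+1}$ and homomorphisms $\rho_t:B\to A_t$. Here $\rho_0$ is multiplication by the block idempotent, and $\rho_{s+1}$ is an isomorphism. It also provides sets $I_t$ of simple $B$-modules, closed under Frobenius twist. These data have the following properties.

- The $(A_t,B)$-bimodule $A_t$ induces a stable equivalence of Morita type.
- There is a complex of bimodules $C_t=(\Pi_t\to A_t)$, with $\Pi_t=\bigoplus_{T\in I_t}P(A_t\otimes_BT)\otimes P(T)^*$, which is a tilting complex for $A_t$.
- We have $A_{t+1}=\mathrm{End}(C_t)^{\rm op}$, and $\rho_{t+1}$ is given by the right action of $B$.
- A summand $X_t$ of $C_t\otimes_BA_{t+1}$ is a Rickard complex, and $X_0\otimes\dots\otimes X_s$ is splendid.

Let $\gamma\in\Gamma_P$. Diagonal automorphisms fix the simple $B$-modules, and field automorphisms permute them as Frobenius twists do. So $\gamma$ preserves each $I_t$.

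We construct semilinear automorphisms $\gamma_t$ of $A_t$ with $\gamma_t\rho_t=\rho_t\gamma$, starting from $\gamma_0=\gamma$. Given $\gamma_t$, the terms of $C_t$ are stable under $(\gamma_t,\gamma)$. By Lemma 7.1, so is $C_t$. Conjugation by an isomorphism with the twist defines $\gamma_{t+1}$.

The complex $C_t\otimes_BA_{t+1}$ is then stable under $(\gamma_t,\gamma_{t+1})$. Its term $\Pi_t\otimes_BA_{t+1}$ is projective. Its other term induces a stable equivalence of Morita type, so it has exactly one non-projective indecomposable summand. Hence $X_t$ is the only indecomposable summand of the complex with a non-projective term, and it is stable.

Finally, $\rho_{s+1}$ identifies $\gamma_{s+1}$ with $\gamma$. So the tensor product of the $X_t$ is $\gamma$-stable. $\square$

**Proposition 7.3.** *A block $b$ with a cyclic defect group $P$ is $\Gamma$-good for every $\Gamma$ fixing it.*

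*Proof.* By Lemma 5.2, we may assume that $b$ is not nilpotent. Let $H$ be the normaliser of the subgroup of order $p$ in $P$, and let $d$ be the Brauer correspondent of $b$ in $H$. We use the following facts from [Gr] and [Li2, Chapter 11].

The block $d$ is inertial, so it is good by Lemma 5.2. The unique non-projective summand $M$ of $bkGd$ induces a stable equivalence between $A=kGb$ and $B=kHd$.

A *hook* at a vertex of the Brauer tree is a uniserial module whose composition factors are the edges at that vertex, in cyclic order and with the multiplicity of the vertex. The vertices can be coloured alternately black and white so that the modules $M\otimes T$, for $T$ simple, are exactly the hooks at black vertices. If such a hook has top $s$, then its Heller translate is the hook with socle $s$ at the white end of $s$.

The group $\Gamma_P$ fixes $M$ and permutes the hooks. So it acts on the tree, preserving the colours and the exceptional vertex, if there is one. It therefore fixes a vertex $v$, which we take to be the exceptional one when that exists.

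Let $I$ be the set of those $T$ for which the top of $M\otimes T$ has its black end nearer to $v$. Let $X=(\Pi\to M)$, where
$$\Pi=\bigoplus_{T\in I}P(M\otimes T)\otimes P(T)^*$$
is the corresponding summand of a projective cover of $M$. This is Rouquier's complex [Ro1]. We check that it is a Rickard complex for our choice of $v$.

The objects $X\otimes T$ are indexed by the vertices $w\ne v$. For black $w$ we get the hook $L_w$ whose top is the edge leading towards $v$. For white $w$ we get $L_w[1]$, where $L_w$ is the hook with that edge as its socle. These hooks are multiplicity free, and two of the same colour have no common composition factor.

Let $w$ be black and $w'$ white. Then $\mathrm{Hom}(L_w,L_{w'})=0$, since the image of a non-zero map would be an edge leading towards $v$ from both its ends. Also $\mathrm{Ext}^1(L_w,L_{w'})=0$, since it is a space of stable homomorphisms between distinct simple $B$-modules. Thus
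$$\mathrm{Hom}(X\otimes T,X\otimes T'[n])\cong\mathrm{Hom}(T,T'[n])\qquad(n\le0).$$

As $M$ is a stable equivalence, $X^*\otimes X\simeq B\oplus C$ for a self-dual minimal complex $C$ of projective bimodules. The last display says that $C$ vanishes in cohomological degrees $\le0$. By self-duality, $C=0$.

Similarly $X\otimes X^*\simeq A\oplus C'$. This complex is now homotopy equivalent to its tensor square, which forces $C'\simeq0$. So $X$ is a splendid Rickard complex.

The terms of $X$ are $\Gamma_P$-stable. By Lemma 7.1, so is $X$. Apply Lemma 2.3. $\square$

*Proof of Theorem 1.5.* We verify the hypothesis of Proposition 6.1 and then apply Lemma 2.4. Let $H=KP$ have a block of type $S$, where $S$ is a section of $G$. Put $Q=P\cap K\neq1$, which is a defect group of a block of $kK$.

Suppose that $S$ is of Lie type in characteristic $p$. As $Z(K)$ is a $p'$-group, $K$ is a quotient of the simply connected group. By [Hu], $Q$ is a Sylow $p$-subgroup of $K$. Since $Q$ is abelian, $K$ is ${\rm SL}(2,p^n)$ or ${\rm PSL}(2,p^n)$. The centraliser of $Q$ in $\mathrm{Aut}(K)={\rm P\Gamma L}(2,p^n)$ is $Q$. So $H=KC_H(K)=K$, and Proposition 7.2 applies, together with Lemma 2.3 when $K$ is a proper quotient of ${\rm SL}(2,p^n)$.

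Suppose that $S$ has non-trivial cyclic Sylow $p$-subgroups. Then $p$ is odd, and distinct Sylow $p$-subgroups intersect trivially [Bl]. A defect group is an intersection of two Sylow subgroups, so $Q$ is a Sylow subgroup of $K$. By Gross's theorem [Gro], a $p$-automorphism of $S$ centralising a Sylow $p$-subgroup is inner. So $H=K$ again, and Proposition 7.3 applies.

Finally, let $G$ have a faithful representation of degree less than $p$ in characteristic $p$. Let $S$ be a non-abelian simple section of order divisible by $p$, and let $G_1\le G$ be minimal with a quotient $G_1/G_2\cong S$. Then every proper normal subgroup of $G_1$ lies in $G_2$. In particular, $G_1$ is perfect and $G_1=O^{p'}(G_1)$.

Some absolutely irreducible constituent of the representation is non-trivial on $G_1$, and its image has $S$ as a quotient. We apply the theorem of Blau and Zhang [BZ], in the form given in [GHT, Theorem 2.1]. This image either has Sylow $p$-subgroups of order $p$, or is, modulo its centre, a direct product of simple groups of Lie type in characteristic $p$. So $G$ satisfies the hypothesis of the theorem. $\square$
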